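\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\CM}{\overline{\mathcal{M}}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\BB}{\mathfrak{B}}
\newcommand{\WW}{\mathfrak{W}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\IH}{\mathbf{H}}
\newcommand{\IS}{\mathbf{S}}
\newcommand{\Ih}{\mathbf{h}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\del}{\partial}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[Higher string equations in SFT]{Higher string equations and a Riemann--Roch formula in Symplectic Field Theory}
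\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fabert and Rossi showed that the string, dilaton and divisor equations hold in SFT homology. We show that the string equation is the first member of an infinite sequence. For every closed contact manifold and in all genera, the $k$-th member identifies a quadratic expression in the commuting Hamiltonians with the insertion of a Hodge class. In genus less than $k$ it is a closed equation for the SFT Hamiltonian. This range is optimal, and there are no other equations of the same shape. These results assume the usual regularity of the moduli spaces. For the circle we prove an unconditional version, and deduce Zagier's conjecture that the eigenvalues of the quantum KdV hierarchy are shifted symmetric functions to all orders.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

To a closed contact manifold $V$, symplectic field theory \cite{EGH} attaches a Hamiltonian $\IH$ which counts holomorphic curves in $\IR\times V$. When gravitational descendants are included \cite{E,F}, its derivatives $\IH_{\alpha,l}$ form a commuting family in SFT homology. One would like to know which relations they satisfy for all $V$.

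Fabert and Rossi \cite{FR1} found three: the string, dilaton and divisor equations. Later work concerns genus zero. Topological recursion was established in cylindrical contact homology \cite{FR2}, and Rossi \cite{R2} obtained a descendant recursion in contact homology and rational SFT. Both rely on additional, non-equivariant curve counts which are not part of $\IH$. To our knowledge, no further equations for the descendant Hamiltonian itself have been found.

In this paper we prove, for every $k\geq1$ and in full SFT homology, the equation
\[
\IH_{0,2k}-\sum_{l}t^{\alpha,l}\,\IH_{\alpha,l+2k-1}
+\frac{\hbar}{2}\sum_{a+b=2k-2}(-1)^a\eta^{\mu\nu}\,\IH_{\mu,a}\star\IH_{\nu,b}
=\frac{(2k)!}{B_{2k}}\,\IH^{\ch_{2k-1}}.
\]
Here $\eta$ is the Poincar\'e pairing of $V$, $B_{2k}$ is a Bernoulli number, and the right side counts curves weighted by a Chern character of the Hodge bundle (Theorem \ref{main}). Suitably read, the case $k=0$ is the string equation. The right side vanishes in genus less than $k$, so in every genus we obtain infinitely many closed equations for $\IH$. Theorem \ref{sharp} shows that neither the list of equations nor the range of genera can be enlarged.

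In Gromov--Witten theory the corresponding equations were derived by Faber and Pandharipande \cite{FP} from Mumford's formula \cite{M}; see \cite{G,CG} for their description by quadratic Hamiltonians. In SFT one cannot just integrate Mumford's formula, because the moduli spaces have boundary. The formula has to hold coherently over all moduli spaces at once, and we show that the obstructions to this vanish for reasons of weight. This use of weights is modelled on formality theorems \cite{GNPR,CH}. A second difficulty is that the two branches of a node lie at the same height in $\IR\times V$. Moving them apart produces the Weyl product.

Finally we treat the circle by algebraic geometry. There our equation determines the spectrum of the quantum KdV hierarchy of Buryak and Rossi \cite{BR}. The eigenvalues were known to be shifted symmetric functions at order zero \cite{Du} and order one \cite{IR} in the dispersion parameter. We prove this to all orders, as conjectured by Zagier, together with the refined formula conjectured by van Ittersum and Ruzza \cite{IR}.

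As in \cite{F,FR1,FR2,R2}, statements about SFT moduli spaces are proved up to transversality. The assumptions are listed in Section \ref{setup}. The results on moduli of curves in Sections \ref{framed} and \ref{special}, Theorem \ref{spectrum} and Corollary \ref{zagier} do not depend on them.

\section{SFT with descendants and coherent classes}

\subsection{The Hamiltonian}\label{setup}
Fix a nondegenerate contact form on $V$, a cylindrical almost complex structure, and closed homogeneous forms $\theta_0=1,\theta_1,\dots,\theta_N$ giving a basis of $H^*(V)$. Let $\WW$ be the Weyl algebra of \cite{EGH,FR1}, with variables $p_\gamma,q_\gamma,\hbar,z,t^{\alpha,l}$ and $[p_\gamma,q_\gamma]=\kappa_\gamma\hbar$. We write $M$ for a compactified moduli space \cite{BEHWZ} of connected curves with marked points and asymptotic markers, modulo $\IR$. Constant curves are included, as in \cite{EGH}. Unmarked orbit cylinders are never counted as components.

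\medskip\noindent
{\bf Standing assumption.} We treat the moduli spaces of connected or disconnected curves as compact oriented (weighted branched) manifolds with corners, having the structure they have in the regular case:
\begin{itemize}
\item[(A1)] The boundary faces are the spaces of two-level buildings, compatibly with orientations, domains, gluing angles and evaluation maps. The maps which forget components are smooth.
\item[(A2)] The map which forgets a marked point is the universal curve.
\item[(A3)] The smoothing parameters of interior nodes vanish transversally to each other and to all faces. Normalizing a node identifies the nodal locus with the transversally cut out locus $u(x)=u(y)$ among curves $u$ with two more marked points.
\end{itemize}
The first two properties are used in \cite{FR1}. The third is the splitting property of Gromov--Witten theory.

\medskip
On the cotangent line at the $i$-th marked point we choose \emph{coherent} unitary connections: over each face, the connection is pulled back from the component carrying the point. Their Chern forms $\psi_i$ are the de Rham version of the coherent sections of \cite{F}. On a space with $r$ marked points put
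\[
\Theta=\frac1{r!}\prod_{i=1}^r\Bigl(\sum_{\alpha,l}t^{\alpha,l}\ev_i^*\theta_\alpha\wedge\psi_i^l\Bigr),
\qquad\text{and let}\qquad \IH=\sum_M\int_M\Theta\;\in\hbar^{-1}\WW .
\]
Here and below, an integral includes the monomial $\hbar^{g-1}q^{\Gamma^-}p^{\Gamma^+}z^A$ and the usual combinatorial factor. We have $[\IH,\IH]=0$, and SFT homology is the homology of $D=[\IH,\cdot]$ on $\hbar^{-1}\WW$. The left derivatives $\IH_{\alpha,l}=\del\IH/\del t^{\alpha,l}$ are cycles. We say that an element \emph{vanishes through genus $g$} if it lies in $D(\hbar^{-1}\WW)+\hbar^g\WW$. For $g=0$ this is vanishing in rational SFT homology.

Constant three-pointed spheres contribute $\frac1{2\hbar}\eta_{\mu\nu}t^{\mu,0}t^{\nu,0}$ to $\IH_{0,0}$. This defines a symmetric matrix $\eta_{\mu\nu}=\pm\int_V\theta_\mu\wedge\theta_\nu$ and fixes our signs. Its inverse is $\eta^{\mu\nu}$.

We will use the following variant of $[\IH,\IH]=0$. Consider curves with a distinguished marked point or node. Let $\sigma$ be forms on their moduli spaces which restrict, on each face, to the product of $\sigma$ on the distinguished component and $\Theta$ on the others. Then Stokes' theorem gives
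\begin{equation}\label{stokes}
\sum\int d\sigma=\pm D\Bigl(\sum\int\sigma\Bigr).
\end{equation}
Indeed, a face with two components on one level contributes nothing, since the integrand does not see their relative height. The other faces give the commutator. Applied to Chern--Simons forms, (\ref{stokes}) shows that a coherent change of the connections over the distinguished component changes a count only by a boundary.

\subsection{Coherent classes}
A \emph{type} $T$ with $m\geq1$ levels is a finite connected graph whose vertices are distributed over nonempty levels $1,\dots,m$, from top to bottom, with no edge inside a level. Each vertex has a genus, marked points, and positive and negative legs. Its punctures are its legs and edges, an edge being negative at its upper end and positive at its lower end. We require that a vertex with punctures has a positive one. Note that a type with one level has a single vertex.

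There are two operations on types. We may merge two adjacent levels, contracting the edges between them. Or we may remove the top or bottom level and keep one connected component, discarding empty levels. A \emph{system} $X$ consists of spaces or stacks $X_T$, with maps $f:X_T\to X_{T'}$ for these operations and for isomorphisms, compatible with composition. A system of sheaves $\mathcal F$ consists of complexes of sheaves $\mathcal F_T$ with compatible maps $f^*\mathcal F_{T'}\to\mathcal F_T$.

Let $\CC(X;\mathcal F)$ be the total complex of the double complex whose column number $m-1$ is
\[
\prod_{T\text{ with }m\text{ levels}}R\Gamma(X_T,\mathcal F_T)^{\Aut T}.
\]
The horizontal differential has component $\delta=\sum_{i=0}^m(-1)^i\delta_i$ on a type with $m$ levels. For $0<i<m$, $\delta_i$ is the pull-back under merging levels $i$ and $i+1$. The map $\delta_0$ is the sum of the pull-backs from those components, left after removing the top level, which meet all remaining levels. The map $\delta_m$ is defined in the same way with the bottom level. We have $\delta^2=0$, because this is the normalized complex of the cosimplicial object obtained by allowing empty levels.

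For constant coefficients we denote the cohomology by $\HH^*(X)$ and call its elements \emph{coherent classes}. The \emph{leading term} of a coherent class is its image in the product of the $H^*(X_T)$ over one-vertex types. All of this also makes sense if we use only types of total genus at most $g$.

The SFT moduli spaces form a system. Here $M_T$ is the space of buildings of type $T$, with one $\IR$-quotient for each level and arbitrary Reeb orbits on legs and edges. The merging maps glue so that asymptotic markers match, and they are finite coverings of the boundary faces. We compute $\CC(M;\IR)$ with differential forms and put
\[
\Phi(\omega)=\sum_T\pm\int_{M_T}\omega_T\wedge\Theta\;\in\hbar^{-1}\WW .
\]
In this sum the legs carry good orbits, every leg and edge has weight $1/\kappa_\gamma$, we divide by $|\Aut T|$, and the signs are the Koszul signs of the bar construction.

\begin{lemma}\label{phi}
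The map $\Phi$ induces a map $\HH^*(M)\to H_*(\hbar^{-1}\WW,D)$. If a class becomes zero on restriction to types of genus at most $g$, then its image vanishes through genus $g$.
\end{lemma}

\begin{proof}
Apply $\Phi$ to the total differential of $\omega$. By Stokes' theorem and (A1), the terms with $d\omega$ cancel those with $\delta_i\omega$, $0<i<m$. A term of $\delta_0\omega\wedge\Theta$ belongs to a component $c$ and is pulled back under
\[
M_T\longrightarrow M_c\times\prod_{v\notin c}M_v .
\]
This map lowers the dimension unless the top level is a single vertex $v$ and $c$ is everything else. In that case the integral factors. If an edge at $v$ carries a bad orbit, the factor $\int_{M_v}\Theta$ is zero, since rotating the marker preserves $\Theta$ and reverses the orientation. What remains is the sum of the terms of $\IH\star\Phi(\omega)$ with at least one contraction. Likewise $\delta_m$ gives those of $\Phi(\omega)\star\IH$. The total is $\pm D\Phi(\omega)$. Finally, types of genus greater than $g$ contribute to $\hbar^g\WW$.
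\end{proof}

\section{Higher string equations in SFT}

We first prove a coherent form of Mumford's formula on the moduli stacks of domains, and then compute its image under $\Phi$.

\subsection{Framed prestable curves}\label{framed}
For a vertex $v$ with punctures, let $\MM_v$ be the smooth Artin stack over $\IQ$ of connected prestable curves with the given genus, marked points and punctures, together with a nonzero tangent vector at each puncture. If $v$ has no punctures, let $\MM_v=\CM_{g,r}$. The stacks $\MM_T=\prod_v\MM_v$ form a system, in which merging glues punctures to nodes.

The domain of a building, with its breaking orbits regarded as nodes, is such a curve. The markers give tangent vectors up to positive factors, and these factors do not affect cohomology. We thus get a map $\HH^*(\MM)\to\HH^*(M)$, and we write $\Phi$ also for the composition.

Let $\IE$ be the Hodge bundle, $\pi$ the universal curve and $\kappa_j=\pi_*c_1(\omega_{\log})^{j+1}$. Let $\iota$ be the natural map from the stack of curves with a chosen node with ordered branches $x,y$. Mumford's formula \cite{M,FP} says that on $\CM_{g,n}$, for $j=2k-1$,
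\begin{equation}\label{mumford}
\kappa_j-\sum_{i}\psi_i^j+\frac12\sum_{a+b=j-1}(-1)^a\iota_*(\psi_x^a\psi_y^b)=\frac{(2k)!}{B_{2k}}\ch_j(\IE).
\end{equation}
Moreover $\ch_j(\IE)=0$ if $g<k$.

Fix primes $\mathsf p\neq\ell$ and a geometric Frobenius element $\Fr\in\operatorname{Gal}(\overline\IQ/\IQ)$ at $\mathsf p$. We call a stack \emph{pure} if, for all $i$, the eigenvalues of $\Fr$ on its $\ell$-adic $H^i$ have absolute value $\mathsf p^{i/2}$. The stacks $\CM_{g,n}$ are smooth and proper over $\IZ$, hence pure \cite{De}.

\begin{lemma}\label{pure}
Every $\MM_T$ is pure. Formula (\ref{mumford}), with $i$ running over the marked points, holds on $\MM_v$, and its right side is zero in genus less than $k$.
\end{lemma}

\begin{proof}
We may assume that there is a puncture. Consider first the stack $\MM'$ of curves without tangent vectors. Its unstable irreducible components are spheres with one or two special points. Group the curves according to the dual graph obtained by smoothing all nodes which do not lie on an unstable component. This gives smooth locally closed substacks $Z$. Each is a finite quotient of $\prod\CM_{g_w,n_w}\times BA$, where $A$ has one factor $\mathbb G_m$ or $\operatorname{Aff}(1)$ for each unstable component. In particular $Z$ is pure.

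Smoothing a node on an unstable component strictly decreases $\dim\Aut$. So the $Z$ are the connected components of the level sets of this upper semicontinuous function, and only finitely many have a given codimension. The normal bundle of $Z$ has one line $T_x\otimes T_y$ for each node on an unstable component, and $A$ acts nontrivially on each line. Its Euler class is therefore not a zero divisor. As in \cite{AB}, induction with the Gysin sequences shows that
\[
H^*(\MM')\longrightarrow\prod_ZH^*(Z)
\]
is injective. Hence $\MM'$ is pure, and identities on $\MM'$ can be checked on each $Z$.

Let $i$ in (\ref{mumford}) run for now over marked points and punctures. Both sides are additive under gluing. For the left side this follows from the self-intersection formula, because
\[
-(\psi_x+\psi_y)\sum_{a+b=j-1}(-1)^a\psi_x^a\psi_y^b=-\psi_x^j-\psi_y^j .
\]
So it remains to consider unstable spheres, where $\IE=0$. With two special points, $\kappa_j=0$ and $\psi_1=-\psi_2$. With one, localization on the sphere gives $\kappa_j=(-\psi_1)^{j+1}/\psi_1=\psi_1^j$. This proves both identities on $\MM'$. They pull back to $\MM_v$, where the $\psi$-classes of the punctures are zero.

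For the purity of $\MM_v$, take a curve $C$ with tangent vectors $\xi$ and blow up the punctures of $\{0\}\times C$ in $\mathbb A^1\times C$. If $w$ is the coordinate on $\mathbb A^1$, the vectors $w\xi$ extend to nonzero vectors at $w=0$. We get a map $\mathbb A^1\times\MM_v\to\MM_v$ which is the identity at $w=1$. At $w=0$ it attaches a rigid framed sphere at each puncture, so it factors through $\MM'$. Thus $H^*(\MM')\to H^*(\MM_v)$ is surjective. (This is the familiar trivialization of the circle action by nodal annuli; compare \cite{DC}.) The K\"unneth formula finishes the proof.
\end{proof}

\begin{lemma}\label{weight}
Let $\mu\in\HH^{2j}(\MM)$ be an $\ell$-adic class with $\Fr\mu=\mathsf p^j\mu$. If its leading term is zero, then $\mu=0$. The same holds for types of bounded genus.
\end{lemma}

\begin{proof}
Let $\CC'\subset\CC(\MM;\IQ_\ell)$ be obtained by canonically truncating each $R\Gamma(\MM_T)$ to degrees less than $2j$. The quotient has no cohomology below degree $2j$, and its $H^{2j}$ embeds in the space of leading terms. So $H^{2j}(\CC')$ is exactly the space of classes with zero leading term. By purity, $\Fr-\mathsf p^j$ is a quasi-isomorphism on each column of $\CC'$, and hence on $\CC'$.
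\end{proof}

\subsection{Special coherent classes}\label{special}
We now lift each term of (\ref{mumford}) to a coherent class. The complex $\CC(\MM;\IQ)$ is a directed relative of the deformation complexes of \cite{DSVV}.

Suppose we are given spaces $Y_v\to\MM_v$. Let $\pi:Y_T\to\MM_T$ be the disjoint union of their pull-backs over the vertices of $T$. Suppose that merging lifts to maps $Y_T\to Y_{T'}$, and that the $Y_T$ carry line bundles compatible with these maps. Then $R\pi_*\IQ$ is a system of sheaves, where we extend by zero when passing to a component.

A polynomial $P$ in the Chern classes of these line bundles gives a canonical class in the cohomology of $\CC(\MM;R\pi_*\IQ)$. Namely, represent $P$ by a cocycle on a power of $B\mathbb G_m$ and pull it back to the one-vertex types. The result is closed: on a two-level type, $\delta_1P$ is the pull-back to all of $Y_T$, while $\delta_0P$ and $\delta_2P$ are its parts over the two levels. A map of systems $R\pi_*\IQ\to\IQ[d]$ now produces a coherent class. We use four cases.

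\smallskip\noindent
(i) \emph{Marked points.} Let $Y_v$ be the set of marked points, with the cotangent line, and let $P=c_1^j$. Summing over the points gives a class $\mathsf P_j$.

\smallskip\noindent
(ii) \emph{The universal curve.} Let $Y_v$ be the universal curve, with $\omega_{\log}$, and let $P=c_1^{j+1}$. The trace $R\pi_*\IQ\to R^2\pi_*\IQ[-2]\to\IQ[-2]$ adds up the degrees on all irreducible components, so it commutes with partial normalization. We obtain a class $\mathsf K_j$.

\smallskip\noindent
(iii) \emph{Nodes.} Let $Y_v$ be the stack of nodes with ordered branches, and let $P=\psi_x^a\psi_y^b$. Let $\mathcal N_T$ be the sheaf whose stalk is the free abelian group on the nodes of the curves at the vertices. The canonical log structure \cite{K} gives an extension
\begin{equation}\label{log}
0\to\mathcal O^*\to\mathcal E_T\to\mathcal N_T\to0 ,
\end{equation}
in which the preimage of a node is the torsor of its local smoothing parameters.

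These extensions form a system. Under merging, a smoothing parameter of an old node pulls back to a smoothing parameter. If $s$ is a smoothing parameter of a new node, then $ds$ generates $T_x^*\otimes T_y^*$, and we send $s$ to the unit $ds(\xi_x\otimes\xi_y)$. The exponential or Kummer sequence now gives a map of systems
\[
\pi_*\IZ\to\mathcal N\to\mathcal O^*[1]\to\IZ(1)[2],
\]
with $\IZ_\ell(1)$ in the \'etale case. On each $\MM_T$ it is the Gysin map. We obtain a class $\mathsf N_{a,b}$.

\smallskip\noindent
(iv) \emph{The Hodge bundle.} Let $F_v$ be the bundle of sections of $\omega$ with at most simple poles at the positive punctures. It is an extension of a trivial bundle by $\IE$. Call a set $I$ of vertices of $T$ \emph{upper} if it contains the upper end of each edge whose lower end it contains. The corresponding sections on the glued curve which vanish outside $I$ form a bundle $F_I$. Every connected component of $I$ has a positive leg, so the relevant $H^1$ vanishes, and $F_{I\cup v}/F_I=F_v$ whenever $I\cup v$ is also upper. Hence the family $(F_I)$ is locally isomorphic to $(\bigoplus_{v\in I}F_v)$.

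Let $\BB_T$ be the stack of such locally split families. These stacks form a system, by forgetting subbundles and passing to subquotients, and $\MM$ maps to $\BB$. Let $\BB'$ be the system in which each $F_v$ is an unordered sum of lines and merging is direct sum. Since $\BB_T$ classifies an extension of a product of general linear groups by a unipotent group, $\BB'_T\to\BB_T$ is an isomorphism on rational cohomology. Thus $\HH^*(\BB)=\HH^*(\BB')$. On $\BB'$ apply construction (i) to the set of lines and $P=c_1^j/j!$. Pulling back to $\MM$ gives a class $\mathsf{ch}_j$, with leading term $\ch_j(\IE)$ for $j>0$. We put
\[
\IH^{\ch_j}=\Phi(\mathsf{ch}_j).
\]
Concretely, $\IH^{\ch_j}=\sum_M\int_M\ch_j(F,\nabla)\wedge\Theta$, for connections which on each face preserve the $F_I$ and induce the chosen connections on the $F_v$. This is Chern--Weil theory: the transgression forms between block triangular connections with the same diagonal blocks are zero.

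\begin{proposition}\label{coherent}
For $j=2k-1$ we have in $\HH^{2j}(\MM)$
\[
\mathsf K_j-\mathsf P_j+\frac12\sum_{a+b=j-1}(-1)^a\,\mathsf N_{a,b}=\frac{(2k)!}{B_{2k}}\,\mathsf{ch}_j .
\]
On types of genus less than $k$ we have $\mathsf{ch}_j=0$.
\end{proposition}

\begin{proof}
It suffices to check this with $\IQ_\ell$-coefficients, and hence in \'etale cohomology. All four classes are built from Chern classes, traces and the sequence (\ref{log}), on systems defined over $\IQ$. They are therefore Galois invariant classes with coefficients in $\IQ_\ell(j)$. In other words, $\Fr$ acts on them by $\mathsf p^j$. Both claims hold for leading terms by Lemma \ref{pure}, so Lemma \ref{weight} applies.
\end{proof}

\subsection{The Hamiltonians of the special classes}

\begin{proposition}\label{evaluate}
For $j\geq1$ and $a,b\geq0$ we have in SFT homology
\[
\Phi(\mathsf P_j)=\sum_l t^{\alpha,l}\IH_{\alpha,l+j},\qquad
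\Phi(\mathsf K_j)=\IH_{0,j+1},\qquad
\Phi(\mathsf N_{a,b})=\hbar\,\eta^{\mu\nu}\,\IH_{\mu,a}\star\IH_{\nu,b}.
\]
\end{proposition}

\begin{proof}
\emph{Marked points.} The class $\mathsf P_j$ is represented by the forms $\sum_i\psi_i^j$ on one-vertex types. This gives the first formula.

\smallskip
\emph{The universal curve.} The element $\IH_{0,j+1}$ is the integral of $\psi_*^{j+1}\wedge\Theta$ over the spaces with a distinguished marked point $*$. By (\ref{stokes}) we may choose the connections over these spaces as we like, subject to coherence. By (A2) the cotangent line at $*$ is $\omega_{\log}$. The residue trivializes it at marked points and punctures, and up to sign at nodes. By induction over the moduli spaces we can therefore choose its connection to be flat near all these points and along long necks.

For $i\neq*$, the $i$-th cotangent line is a pull-back under the forgetful map $\pi$, away from the divisor where $*$ and $i$ collide. We use the pulled back connection outside a neighbourhood of this divisor on which $\psi_*=0$. Then
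\[
\psi_*^{j+1}\wedge\Theta=\psi_*^{j+1}\wedge\pi^*\Theta .
\]
The fibre integrals of $\psi_*^{j+1}$ are additive on faces and represent $\mathsf K_j$. The map $\pi$ is undefined only for orbit cylinders with one point, constant three-pointed spheres and constant one-pointed tori. These contribute nothing because $j+1\geq2$. This proves the second formula.

\smallskip
\emph{Nodes, first step.} Over $M_T$ the domain has interior nodes and nodes which come from breaking along Reeb orbits. We claim that the latter do not contribute. Pull back (\ref{log}) and take phases, so that $\mathcal O^*$ is replaced by continuous circle-valued functions. This does not change the map to $\IZ(1)[2]$.

If $s$ is a smoothing parameter of a breaking node, then $s/|s|$ extends continuously to the boundary, where it is the gluing angle. So $s\mapsto s/|s|$ maps our extension to the analogous extension formed with interior nodes only. This is a map of systems. Indeed, gluing matches the markers, so on a face the limit of $s/|s|$ is the phase of the unit $ds(\xi_x\otimes\xi_y)$ used in (iii).

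Hence $\mathsf N_{a,b}$ pulls back to the Gysin image of $\psi_x^a\psi_y^b$ from the locus $Y$ of curves with an ordered interior node. By (A3), $Y$ is transverse to all faces, so the proof of Lemma \ref{phi} also applies to currents of integration along $Y$ and to their angular primitives. Thus
\begin{equation}\label{nodal}
\Phi(\mathsf N_{a,b})=\sum\int_Y\psi_x^a\psi_y^b\wedge\Theta .
\end{equation}

\emph{Nodes, second step.} Let $N$ be the compactified space, modulo one common $\IR$, of curves with two distinguished points $x,y$, in which every connected component contains $x$ or $y$. Curves with two components are weighted by $\hbar^{g_1+g_2-2}$. Let $\tau:N\to[-\infty,\infty]$ be the height of $x$ minus the height of $y$. By (A3), $Y$ is the transverse preimage of $\{0\}\times\Delta_V$ under $(\tau,\ev_x,\ev_y)$, and closing up the node multiplies the weight by $\hbar$. By (\ref{stokes}) we may use in (\ref{nodal}) the connections coming from $N$.

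Let $\Pi$ be the linear combination of the forms $\theta_\mu\otimes\theta_\nu$ which is dual to the diagonal $\Delta_V$. Let $\chi(\tau)$ be a smooth function equal to $0$ near $-\infty$ and to $1$ near $+\infty$. The current $[\{0\}\times\Delta_V]$ is cohomologous with compact supports to $d\chi\wedge\Pi$. So it has a primitive $f$, with an angular singularity along $\{0\}\times\Delta_V$, such that $f=0$ for $\tau\ll0$ and $f=\Pi$ for $\tau\gg0$. Put
\[
\mathbf B=\hbar\sum\int_N(\tau,\ev_x,\ev_y)^*f\wedge\psi_x^a\psi_y^b\wedge\Theta\;\in\hbar^{-1}\WW .
\]
By Stokes' theorem, (\ref{nodal}) is the integral of the same form over the faces of $N$. There are three kinds.
\begin{itemize}
\item If $x$ is on a lower level than $y$, then $f=0$.
\item If $x$ and $y$ are on the same level, the only relative height which the integrand sees is $\tau$. So we may assume that this level has no further component and that the other level has exactly one. These faces give $\pm D\mathbf B$.
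\item If $x$ is on a higher level than $y$, then $f=\Pi$, and we may assume that each level has one component. The two components are joined along any number of orbits, possibly none. These faces give $\hbar\,\epsilon^{\mu\nu}\IH_{\mu,a}\star\IH_{\nu,b}$.
\end{itemize}
Here $\epsilon^{\mu\nu}$ are the coefficients of $\Pi$, up to signs depending only on degrees. To fix them, note that attaching a constant three-pointed sphere carrying $1$ and $\theta_\alpha$ at a marked point has the effect of inserting $\theta_\alpha$ there. By our definition of $\eta_{\mu\nu}$, this says that $\epsilon^{\mu\nu}=\eta^{\mu\nu}$.
\end{proof}

\subsection{The equations}
To exhibit the relation with the string equation, we extend the Hamiltonians to negative indices, in the manner of \cite{G}:
\[
\IH_{\mu,-1-l}=\hbar^{-1}(-1)^l\,\eta_{\mu\nu}\,(t^{\nu,l}-\delta^\nu_0\delta^l_1),\qquad l\geq0 .
\]
For $k\geq0$ put
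\[
\IS_k=\frac\hbar2\sum_{\substack{a,b\in\IZ\\ a+b=2k-2}}(-1)^a\,\eta^{\mu\nu}\,\IH_{\mu,a}\star\IH_{\nu,b}.
\]
Then
\[
\IS_0=\IH_{0,0}-\sum_l t^{\alpha,l+1}\IH_{\alpha,l}-\frac1{2\hbar}\eta_{\mu\nu}t^{\mu,0}t^{\nu,0},
\]
so the string equation of \cite{FR1} reads $\IS_0=0$. For $k\geq1$, $\IS_k$ is the left side of the equation in the introduction.

\begin{theorem}\label{main}
Under the standing assumption, for every closed contact manifold and every $k\geq1$ the following \emph{higher string equation} holds:
\[
\IS_k=\frac{(2k)!}{B_{2k}}\,\IH^{\ch_{2k-1}}\;\in H_*(\hbar^{-1}\WW,[\IH,\cdot]).
\]
Moreover, $\IS_k$ vanishes through genus $k-1$.
\end{theorem}

\begin{proof}
Apply $\Phi$ to Proposition \ref{coherent}, and use Lemma \ref{phi} and Proposition \ref{evaluate}.
\end{proof}

\begin{corollary}
For all $k\geq1$, the rational Hamiltonian $\Ih$ satisfies in rational SFT homology
\[
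\Ih_{0,2k}=\sum_l t^{\alpha,l}\,\Ih_{\alpha,l+2k-1}-\frac12\sum_{a=0}^{2k-2}(-1)^a\eta^{\mu\nu}\,\Ih_{\mu,a}\,\Ih_{\nu,2k-2-a}.
\]
\end{corollary}

At $t=0$ this expresses every even descendant of the unit through lower descendants. The first case, $\Ih_{0,2}=-\frac12\eta^{\mu\nu}\Ih_{\mu,0}\Ih_{\nu,0}$, involves only primary Hamiltonians on the right.

\section{The circle and the quantum KdV hierarchy}

\subsection{The spectrum}
For $V=S^1$ the curve counts are integrals over double ramification cycles, and the standing assumption is not needed. Set $\hbar=1$. For $a>0$ let $p_{-a}=q_a$ and $p_a=a\,\del/\del q_a$ act on $\IQ[q_1,q_2,\dots]$. With $s(\psi)=\sum_{l\geq0} s_l\psi^l$ and $\Lambda=\exp\sum_{k\geq1}x_k\ch_{2k-1}(\IE)$, define
\[
G_d(s,x)=\sum_{g,n,r}\frac1{n!\,r!}\sum_{\substack{a_i\neq0\\ \sum a_i=0}}
\Bigl(\int_{\mathrm{DR}_g(0^{r+1},a_1,\dots,a_n)}\Lambda\,\psi_0^d\prod_{i=1}^rs(\psi_i)\Bigr):\!p_{a_1}\cdots p_{a_n}\!:\,,
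\]
where $0,\dots,r$ are the points of weight zero. For $s(\psi)=c$ and $x_k=(2k-2)!\,\epsilon^{2k-1}$ we have $\Lambda=\sum\epsilon^i\lambda_i$. The $G_d$ are then the quantum KdV Hamiltonians of \cite{BR}, normalized as in \cite{IR}.

For a partition $\lambda$ define the shifted symmetric functions $Q_m(\lambda)$ by
\[
e_\lambda(y)=\sum_{i\geq1}e^{y(\lambda_i-i+1/2)}=\sum_mQ_m(\lambda)\,y^{m-1}.
\]
Thus $Q_0=1$, $Q_1=0$ and $Q_m=0$ for $m<0$. Write $\del_j=\del/\del s_j$.

\begin{theorem}\label{spectrum}
The $G_d$ are simultaneously diagonalizable over $\IQ[[s,x]]$. Their eigenvalues $E_d=E_d(\lambda;s,x)$ are determined by $E_d(\lambda;0,0)=Q_{d+2}(\lambda)$ and the following equations, where $E_{-1}=s_0$. For $x=0$,
\begin{equation}\label{vir}
\del_jE_d=\sum_{l\geq1}\binom{l+j-1}{j}s_l\,\del_{l+j-1}E_d+\binom{d+j}{j}E_{d+j-1}.
\end{equation}
For all $x$,
\begin{equation}\label{flow}
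\frac{(2k)!}{B_{2k}}\frac{\del E_d}{\del x_k}=\del_{2k}E_d-\sum_{l\geq0}s_l\,\del_{l+2k-1}E_d-E_{d+2k-1}+\sum_{a=0}^{2k-2}(-1)^aE_a\,\del_{2k-2-a}E_d .
\end{equation}
\end{theorem}

Equation (\ref{flow}) is the form which the higher string equation takes on the spectrum.

\begin{proof}
Consider the disconnected Gromov--Witten theory of $\mathbb P^1$ relative to $0$ and $\infty$, twisted by $\Lambda$. Use variables $s_l$ for the descendants of $1$ and $t_d$ for those of the point class. This theory defines an operator $U(t)$ on $\IQ[q_1,q_2,\dots]$ which preserves the degree $\deg q_a=a$.

The class $\Lambda$ is multiplicative under gluing of curves. So the degeneration formula \cite{L} gives $U(t+t')=U(t)U(t')$, with the same $s,x$ in all three terms. The idempotent $U(0)$ is the identity at $s=x=0$, and hence for all $s,x$. Therefore the operators $\del_{t_d}U(0)$ commute, and they are the normally ordered connected invariants with one point insertion. By rigidification \cite[Lemma 2]{MP}, a point insertion turns the relative virtual class into the rubber virtual class. Thus
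\[
U(t)=\exp\sum_dt_dG_d .
\]

By \cite[Theorem 1]{OP}, see also \cite{Du}, the joint eigenvalues at $s=x=0$ in degree $n$ are $(Q_{d+2}(\lambda))_{d\geq0}$ with $|\lambda|=n$. They are pairwise distinct. By Hensel's lemma the $G_d$ are diagonalizable over $\IQ[[s,x]]$.

Now let $Z_n$ be the disconnected $\Lambda$-twisted series of $\mathbb P^1$ in degree $n$, without relative points. Degenerating $\mathbb P^1$ into two caps and a tube, with all point insertions on the tube, we get
\begin{equation}\label{sum}
Z_n=\sum_{|\lambda|=n}C_\lambda(s,x)\exp\sum_dt_dE_d(\lambda;s,x).
\end{equation}
By \cite[Theorem 1]{OP} again, $C_\lambda(0,0)=(\dim\lambda/n!)^2$, so $C_\lambda$ is a unit. The equations of Faber and Pandharipande \cite{FP} for $\mathbb P^1$ read
\[
\frac{(2k)!}{B_{2k}}\frac{\del Z_n}{\del x_k}=\Bigl(\del_{2k}-\sum_l s_l\del_{l+2k-1}-\sum_lt_l\del_{t_{l+2k-1}}+\sum_{a=0}^{2k-2}(-1)^a\del_{t_a}\del_{2k-2-a}\Bigr)Z_n .
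\]
Substituting (\ref{sum}) gives an identity
\[
\sum_\lambda\Bigl(A_\lambda+\sum_dt_dA_{\lambda,d}\Bigr)\exp\sum_dt_dE_d(\lambda)=0 .
\]
Its coefficients do not depend on $t$, and $A_{\lambda,d}$ is $C_\lambda$ times the difference of the two sides of (\ref{flow}).

Fix $\lambda$. For each $\mu\neq\lambda$ choose $d(\mu)$ such that $E_{d(\mu)}(\lambda)-E_{d(\mu)}(\mu)$ is a unit. The operator $\prod_{\mu\neq\lambda}(\del_{t_{d(\mu)}}-E_{d(\mu)}(\mu))^2$ kills the summands with $\mu\neq\lambda$ and multiplies each $A_{\lambda,d}$ by a unit. Hence $A_{\lambda,d}=0$, which is (\ref{flow}).

For $x=0$ we apply the same argument to the Virasoro constraint $L_{j-1}Z_n=0$ of \cite[Theorem 3]{OP}. The operator $L_{j-1}/j!$ equals
\[
-\del_j+\sum_{l\geq1}\binom{l+j-1}js_l\del_{l+j-1}+\sum_{d+j\geq1}\binom{d+j}jt_d\del_{t_{d+j-1}}+\delta_{j0}\,s_0t_0
\]
plus terms involving only the $s_l$ and the $\del_{t_d}$. Those terms do not affect $A_{\lambda,d}$, and we obtain (\ref{vir}). Finally, (\ref{vir}) determines $E_d(\lambda;s,0)$ order by order in $s$, and (\ref{flow}) then determines $E_d$ order by order in $x$.
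\end{proof}

\begin{corollary}\label{zagier}
Give $Q_m$ weight $m$ and $c$ weight $1$. The coefficient of $\epsilon^m$ in the eigenvalue of the $d$-th quantum KdV Hamiltonian is a polynomial in $c,Q_2,Q_3,\dots$, homogeneous of weight $d+2+m$. Moreover, there are polynomials $f_{D,\nu}\in\IQ[d]$ of degree at most $2D$, indexed by $D\geq0$ and partitions $\nu$, such that for $c=0$ and all $d\geq0$
\[
E_d=\sum_{D,\nu}\epsilon^{D+|\nu|}\,f_{D,\nu}(d)\,Q_{d+D+2-\ell(\nu)}\prod_iQ_{\nu_i+1}.
\]
\end{corollary}

The first statement is Zagier's conjecture. The second is the refined conjecture of \cite{IR}, with the degree $2D$ stated there read as an upper bound.

\begin{proof}
Give $s_l$ weight $1-l$ and $x_k$ weight $1-2k$. By (\ref{vir}) and (\ref{flow}), $E_d$ lies in $\IQ[Q_2,Q_3,\dots][[s,x]]$ and has weight $d+2$. This proves the first statement.

Call a sequence of series indexed by $d\geq0$ \emph{tame} if the coefficient of each monomial in $s,x$ is a finite sum of terms
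\[
f(d)\,Q_{d+2+e}\,Q_{m_1}\cdots Q_{m_h},\qquad m_i\geq2,\quad \deg f\leq2(e+h+r_0)+r_1,
\]
where $r_0,r_1$ are the exponents of $s_0,s_1$ in the monomial.

First let $x=0$. If we set $E_{-1-l}=(-1)^l(s_l-\delta_{l1})$, then direct substitution shows that (\ref{vir}) and the initial condition hold for all $d\in\IZ$. By induction on $r$, the coefficient of $s_{j_1}\cdots s_{j_r}$ in $E_d$ is $f(d)Q_{d+2+e}$, with $e=\sum(j_i-1)$ and $\deg f\leq\sum j_i$. Since $j\leq2(j-1)$ for $j\geq2$, this sequence is tame.

The first three terms on the right of (\ref{flow}) preserve tameness. In the last term, the derivative violates the bound by at most $2$. But $E_a$ has positive weight, so each of its monomials contains $s_0$ or some $Q_m$ with $m\geq2$. Multiplying by $E_a$ therefore restores the bound. By induction on the order in $x$, the sequence $(E_d)$ is tame. Now set $s=0$, $D=e+h$ and $\nu_i=m_i-1$. Homogeneity gives the power of $\epsilon$.
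\end{proof}

For example, at $s=0$ the coefficient of $\epsilon$ is $\frac1{24}\bigl(d(d+3)Q_{d+3}+2Q_2Q_{d+1}\bigr)$. This agrees with the first-order formula proved in \cite{IR}.

\subsection{Optimality}
We return to the setting of Theorem \ref{main}.

\begin{theorem}\label{sharp}
Let $j\geq1$ and $g\geq0$. Let $A$, $B$ and $c_a=c_{j-1-a}$ be constants, not all zero. The element
\[
\mathbf R=A\,\IH_{0,j+1}-B\sum_lt^{\alpha,l}\IH_{\alpha,l+j}+\frac\hbar2\sum_{a=0}^{j-1}c_a\,\eta^{\mu\nu}\,\IH_{\mu,a}\star\IH_{\nu,j-1-a}
\]
vanishes through genus $g$ for all closed contact manifolds if and only if $j=2k-1$, $\mathbf R=A\,\IS_k$ and $g<k$.
\end{theorem}

\begin{proof}
One direction is Theorem \ref{main}. For the other, take $V=S^1$ with $\theta_1$ the angular form, and write $s_l=t^{0,l}$. To first order in the odd variables $t^{1,d}$ we have $\IH=\sum t^{1,d}G_d(s,0)$, with the powers of $\hbar$ restored \cite{EGH,E,R1}. The operator $\IH$ preserves the degree on $\IQ[q_1,q_2,\dots]$, and the parts of degree $0$ and $1$ are lines. Hence in any $D$-boundary the constant term and the coefficient of $q_1p_1$ are zero.

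Consider first the constant term in genus zero. Let $\mathcal F(s)$ be the genus zero potential of a point, and let $\mathcal F_l=\del_l\mathcal F$. The coefficient of $\hbar^{-1}t^{1,d}$ in $\mathbf R$ is the derivative $\del_d$ of
\[
A\,\mathcal F_{j+1}-B\sum_l s_l\mathcal F_{l+j}+\frac12\sum_a c_a\mathcal F_a\mathcal F_{j-1-a}.
\]
This series is zero at $s=0$, so it must vanish identically. Put $f(y)=\sum s_ly^l/l!-y$, and let $v$ be the root of $f$ near $0$. Then $\mathcal F=\frac12\int_0^vf^2\,dy$ by \cite{IZ}, so $\mathcal F_l=\int_0^vf\,y^l/l!\,dy$. Our condition becomes
\[
(A-B)\int_0^v\frac{y^{j+1}f(y)}{(j+1)!}\,dy+\frac12\int_0^v\!\!\int_0^vK(y,w)f(y)f(w)\,dy\,dw=0,
\]
where
\[
K(y,w)=\sum_ac_a\frac{y^aw^{j-1-a}}{a!\,(j-1-a)!}-B\,\frac{|y-w|^{j-1}}{(j-1)!}.
\]
Fix $v>0$. By analytic continuation the condition holds for all polynomials $f$ with $f(v)=0$, and these are dense in $L^2[0,v]$. So $A=B$ and $K=0$. As the constants are not all zero, $B\neq0$. Then $|y-w|^{j-1}$ is a polynomial, so $j=2k-1$ and $c_a=(-1)^aB$. Thus $\mathbf R=A\,\IS_k$.

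It remains to show that $\IS_k$ does not vanish through genus $k$. For $\lambda=\emptyset$ and $\lambda=(1)$, the eigenvalue of $G_d(0,0)$ is $\hbar^{d/2}Q_{d+2}(\lambda)$. By (\ref{vir}), $\del_bE_1=(b+1)E_b$ at $s=0$. Hence the coefficient of $t^{1,1}$ in $\IS_k$ has eigenvalue
\[
\hbar^k\Bigl(2k\,Q_{2k+2}+\sum_{\substack{a,b\geq0\\a+b=2k-2}}(-1)^a(b+1)Q_{a+2}Q_{b+2}\Bigr)=-k\,\hbar^k\,[y^{2k}]\;e_\lambda(y)e_\lambda(-y).
\]
With $\varsigma=2\sinh(y/2)$ we have $e_\emptyset=1/\varsigma$ and $e_{(1)}=1/\varsigma+\varsigma$. The two eigenvalues therefore differ by $k\hbar^k[y^{2k}]\varsigma^2=\hbar^k/(2k-1)!$. So $\IS_k$ contains the genus $k$ term
\[
\frac{\hbar^{k-1}}{(2k-1)!}\;t^{1,1}q_1p_1 ,
\]
which occurs in no boundary.
\end{proof}

\end{document}
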